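\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\e}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The torsion of the augmentation category of a Legendrian knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

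\begin{abstract}
We attach a Reidemeister torsion to pairs of augmentations of a Legendrian knot in standard contact $\R^3$. With it we show that the stable tame isomorphism class of the Chekanov--Eliashberg algebra is a strictly finer invariant of Legendrian knots than its quasi-isomorphism class, and hence than the associated Fukaya and sheaf categories. The former separates all $\lceil n^2/2\rceil$ maximal Legendrian representatives of the twist knot $K_{-2n}$, while the latter takes at most $n+1$ values on them. We also prove that the algebra of a doubly Lagrangian slice knot is stable tame isomorphic to that of the unknot, answering a question of Ng, Rutherford, Shende, and Sivek.
\end{abstract}

\maketitle

\section{Introduction}

The Chekanov--Eliashberg dga $\cA(\Lambda)$ of a Legendrian knot $\Lambda$ in standard contact $\R^3$ is freely generated by the Reeb chords of $\Lambda$, together with an invertible element $t$ \cite{Eli,Che,ENS}. Chekanov proved that a Legendrian isotopy changes it by a \emph{stable tame isomorphism}, that is, by elementary changes of generators and by adding or deleting cancelling pairs of generators.

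Most applications use less than this. Linearized contact homology, the augmentation category \cite{NRSSZ}, and the homotopy cardinality of that category \cite{NRSS} depend only on the quasi-isomorphism class of $\cA(\Lambda)$. So do the partially wrapped Fukaya category of $\Lambda$ and the category of sheaves microsupported on $\Lambda$, since these are categories of $\cA(\Lambda)$-modules \cite{EL,AE,GPS2}. Stable tame isomorphism implies quasi-isomorphism (see \cite{EN,MR} for the two relations), but as far as we know, no two Legendrian knots have been shown to satisfy the second relation and not the first. It has thus been unclear whether anything is lost in passing from Chekanov's invariant to these categories.

Our main result is that a good deal is lost, even for twist knots. Let $K_{-2n}$ be the twist knot with $2n+1$ crossings whose maximal Thurston--Bennequin number is $1$, so that $K_{-4}=m(5_2)$. Etnyre, Ng, and V\'ertesi \cite[Theorem~1.1]{ENV} showed that $K_{-2n}$ has exactly $\lceil n^2/2\rceil$ oriented Legendrian representatives with $tb=1$, all with rotation number $0$.

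\begin{theorem}\label{thm:main}
Let $n\geq 3$, and consider the $\lceil n^2/2\rceil$ Legendrian representatives of $K_{-2n}$ with $tb=1$.
\begin{enumerate}
\item No two of them have stable tame isomorphic dgas.
\item Their dgas fall into at most $n+1$ quasi-isomorphism classes.
\end{enumerate}
\end{theorem}

Here the dgas are $\Z$-graded, have integer coefficients, and $t$ does not commute with the Reeb chords; the quasi-isomorphisms are dga maps fixing $t$. The phenomenon is already present in Chekanov's original dga over $\Z/2$.

\begin{corollary}\label{cor:main}
There is a single dga $\cC$ with the following property. For every $n\geq 4$, the knot $K_{-2n}$ has $\lfloor n/2\rfloor$ Legendrian representatives with $(tb,r)=(1,0)$ whose dgas are all quasi-isomorphic to $\cC$, but are pairwise not stable tame isomorphic, even after setting $t=-1$ and reducing coefficients and gradings mod $2$. In particular, one quasi-isomorphism class contains infinitely many stable tame isomorphism classes of Chekanov--Eliashberg dgas.
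\end{corollary}

Twist knots have been a test case since the first examples of Chekanov and Eliashberg. Linearized contact homology separates $n$ of the above representatives \cite{EFM}. To separate the rest, \cite{ENV} appeals to a computation of Ozsv\'ath and Stipsicz \cite{OS} with the Legendrian invariant in knot Floer homology. Theorem~\ref{thm:main} shows that the dga suffices, and that its module category does not. We use \cite{ENV} only for the upper bound on the number of representatives.

The invariant that does the work is a companion to the homotopy cardinality of \cite{NRSS}. The cardinality is built from alternating products of the orders of the cohomology groups of morphism complexes, so it learns nothing from an acyclic complex. But these complexes have preferred bases, given by Reeb chords, and a based acyclic complex has an alternating product of determinants: its Reidemeister torsion. In this way we associate a unit $\tau(\e,\e')$, defined up to sign, to a pair of augmentations whose (slightly modified) morphism complex is acyclic. For twist knots we find
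\[
\tau(\e,\e')=\pm\left(\frac{\e(a_0)}{\e'(a_0)}\right)^{w},
\]
where $a_0$ is a certain Reeb chord and $w$ is an integer read off from the twist region. The quasi-isomorphism class does not determine $w$. The situation resembles that of lens spaces which are homotopy equivalent but not simple homotopy equivalent.

Both equivalence relations appear in a question from \cite[Section~3]{NRSS}. Write $\Lambda_-\prec\Lambda_+$ if there is a Lagrangian concordance from $\Lambda_-$ to $\Lambda_+$, and let $U$ be the unknot with $tb=-1$. A knot with $U\prec\Lambda\prec U$ is called \emph{doubly Lagrangian slice}; see \cite{CNS,CL} for obstructions. Ng, Rutherford, Shende, and Sivek proved that a concordance $L$ from $U$ to such a $\Lambda$ induces an equivalence of augmentation categories, and a quasi-isomorphism of completed dgas. They asked whether the map $\Phi_L:\cA(\Lambda)\to\cA(U)$ is a quasi-isomorphism before completion, and whether it is even a stable tame isomorphism. By Theorem~\ref{thm:main}, the second property is not a formal consequence of the first. We answer both questions.

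\begin{theorem}\label{thm:slice}
Let $\Lambda$ be doubly Lagrangian slice, and let $L$ be a Lagrangian concordance from $U$ to $\Lambda$. Then $\Phi_L$ is a quasi-isomorphism, and $\cA(\Lambda)$ is stable tame isomorphic to $\cA(U)$.
\end{theorem}

The proof of Theorem~\ref{thm:main} is combinatorial. That of Theorem~\ref{thm:slice} is not: it rests on the surgery formula for $\cA(\Lambda)$ and on Li's cobordism functor \cite{Li}, which we recall in Section~\ref{sec:slice}. The passage from quasi-isomorphism to stable tame isomorphism there adapts Whitehead's method of trading cells \cite{Whi}.

Torsion has been used in Floer theory before, for instance by Sullivan \cite{Sul}, Abouzaid and Kragh \cite{AK}, and Kim \cite{Kim}. Closest to our setting is the work of \'Alvarez-Gavela and Igusa \cite{AGI}, continued with Sullivan in \cite{AGIS}, which extracts torsion invariants from generating families for Legendrians in higher-dimensional jet spaces. Our complex is a small extension of the bilinearized complex of Bourgeois and Chantraine \cite{BC}. The torsion subgroups of (bi)linearized homology studied in \cite{LN,BCo} are a different matter, as they are quasi-isomorphism invariants.

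We define the torsion in Section~\ref{sec:torsion}. Section~\ref{sec:twist} contains the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, and Section~\ref{sec:slice} that of Theorem~\ref{thm:slice}.

\section{Torsion}\label{sec:torsion}

We follow the conventions of \cite{EN,NRSSZ}. All of our knots have rotation number $0$. Thus $\cA(\Lambda)=\Z\langle t^{\pm1},a_1,\dots,a_r\rangle$ is $\Z$-graded, with $|t|=0$ and $\partial t=0$. It is \emph{triangular}: the generators can be ordered so that $\partial a_i$ involves only $t^{\pm1}$ and $a_1,\dots,a_{i-1}$. Maps between such dgas preserve degrees and fix $t$.

An \emph{elementary automorphism} sends one generator $a_j$ to $\pm t^ka_jt^l+f$, where $f$ does not involve $a_j$, and fixes the others. A \emph{tame isomorphism} is a dga isomorphism that is a composition of elementary automorphisms and a relabeling of generators. A \emph{stabilization} adjoins generators $e,f$ with $\partial e=f$. Two dgas are \emph{stable tame isomorphic} if they become tame isomorphic after finitely many stabilizations of each.

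Let $R$ be a commutative local ring, for instance a field. In this section and the next, an \emph{augmentation} is a ring map $\e:\cA\to R$ that vanishes on generators of odd degree and satisfies $\e\circ\partial=0$ and $\e(t)=-1$. When $R$ is a field and $\cA=\cA(\Lambda)$, the last condition follows from the others, by a theorem of Leverson \cite{Lev}.

Given augmentations $\e,\e'$, let $K(\e,\e')$ be the free $R$-module with basis $\hat a_1,\dots,\hat a_r,\one$. We grade it mod $2$, giving $\hat a_i$ the parity of $a_i$ and declaring $\one$ to be odd. Define an additive map $D:\cA\to K(\e,\e')$ by
\[
D(t^{\pm1})=0,\qquad D(a_i)=\hat a_i,\qquad D(fg)=\e'(g)D(f)+\e(f)D(g),
\]
and set
\[
d\hat a_i=D(\partial a_i)+\big(\e(a_i)-\e'(a_i)\big)\one,\qquad d\one=0.
\]
The identity $dD(f)=D(\partial f)+(\e(f)-\e'(f))\one$ then holds for every $f\in\cA$, because both sides obey the same product rule as $D$. Taking $f=\partial a_i$ gives $d^2=0$. Up to sign conventions, $K(\e,\e')$ is dual to the subcomplex of the morphism complex $\Hom(\e,\e')$ of \cite{NRSSZ,NRSS} spanned by $y^+$ and the $a_i^+$.

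Now let $K=K_{ev}\oplus K_{odd}$ be any contractible $\Z/2$-graded complex of finitely generated free $R$-modules with a preferred homogeneous basis. Choose a graded complement to the submodule of boundaries. Let $h$ be zero on this complement and inverse to $d$ on the boundaries, and define
\[
\tau(K)=\det\big(d+h:K_{odd}\to K_{ev}\big)\in R^\times/\pm1.
\]
Another choice of complement composes $d+h$ with unipotent maps, so $\tau(K)$ is well defined. As usual \cite{Mil}, if part of the basis spans a contractible subcomplex $K'$ of a based complex $K$, then $K$ is contractible exactly when $K/K'$ is, and in that case $\tau(K)=\tau(K')\tau(K/K')$.

When $K(\e,\e')$ is contractible, we write $\tau(\e,\e')$ for its torsion. For $\cA=\cA(\Lambda)$ the Euler characteristic of $K(\e,\e')$ is $tb(\Lambda)-1$, so this can only happen if $tb(\Lambda)=1$.

Say that a dga map $\phi:\cA\to\cB$ \emph{preserves torsion} if the following holds for every $R$ and all augmentations $\e,\e':\cB\to R$. The complex $K(\e\phi,\e'\phi)$ is contractible if and only if $K(\e,\e')$ is, and then $\tau(\e\phi,\e'\phi)=\tau(\e,\e')$.

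\begin{proposition}\label{prop:invariance}
If $\cA$ and $\cB$ are stable tame isomorphic, then there is a dga map $\cA\to\cB$ that preserves torsion. The same is true for dgas over $\Z/2$ with $t=1$ and a grading mod $2$, if we only use rings $R$ of characteristic $2$.
\end{proposition}

\begin{proof}
We take the composition of the inclusion of $\cA$ into its stabilization, the tame isomorphism, and the projection from the stabilization of $\cB$ onto $\cB$. It suffices to treat each kind of map separately.

A dga map $\phi$ induces a chain map $K(\e\phi,\e'\phi)\to K(\e,\e')$, given by $\hat a_i\mapsto D(\phi(a_i))$ and $\one\mapsto\one$. Suppose that $\phi$ is elementary, with the differential on its target transported from its source. Since $\e(t)=\e'(t)=-1$, the chain map sends $\hat a_j$ to $\pm\hat a_j+D(f)$, where $D(f)$ does not involve $\hat a_j$, and it fixes the other basis elements. It has determinant $\pm1$ in each parity, so $\phi$ preserves torsion. Relabeling affects only signs.

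For the inclusion of $\cA$ into a stabilization, the complex of $\cA$ is a based subcomplex with quotient $\hat e\mapsto\hat f$. This quotient is contractible with torsion $1$, so the inclusion preserves torsion. Finally, if $\pi$ is the projection from a stabilization of $\cB$ to $\cB$, then $\e\pi$ and $\e'\pi$ restrict to $\e$ and $\e'$ on $\cB$, and the claim for $\pi$ follows from the claim for the inclusion.
\end{proof}

\section{Twist knots}\label{sec:twist}

We read fronts from left to right and number strands from top to bottom. Write $\ell_i$, $\sigma_i$, and $r_i$ for a left cusp, a crossing, and a right cusp involving strands $i$ and $i+1$. The tangles
\[
Z=\ell_3\,\sigma_2\,r_1,\qquad S=\ell_1\,\sigma_2\,r_3
\]
are the two Legendrian forms, used in \cite{ENV}, of the half twist $\sigma_1^{-1}$ on the top two strands. Fix $n\geq3$ and put $m=2n-2$. For a word $W$ of length $m$ in $Z$ and $S$, let $\Lambda_W$ be the knot with front
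\[
\ell_1\,\ell_3\,\sigma_2\;W\;\sigma_2\,\sigma_2\,r_1\,r_1 .
\]
Call the first crossing $a_0$, the crossing and right cusp in the $i$th letter $a_i$ and $c_i$, the last two crossings $p$ and $q$, and the last two cusps $e_1$ and $e_2$. These generate the dga $\cA_W$ of the resolution \cite{Ng} of the front. We put the base point on the loop at $e_2$, and orient $\Lambda_W$ so that the disk inside this loop contributes $\pm t$ rather than $\pm t^{-1}$.

Let $z_o$ and $z_e$ be the numbers of letters $Z$ in odd and in even positions of $W$, and set
\[
k=2(n-1-z_o-z_e),\qquad w=z_o-z_e .
\]
Give the four strands to the left of $a_0$ the Maslov potentials $2,1,1,0$. Each $Z$ lowers the potentials of the top two strands by $1$ and each $S$ raises them by $1$, for a total change of $k$. This is consistent with the last two cusps, so $r(\Lambda_W)=0$, and
\[
|a_i|=0,\qquad |c_i|=|e_1|=|e_2|=1,\qquad |p|=k,\qquad |q|=-k .
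\]
There are $m+3$ even generators and $m+2$ odd ones, so $tb(\Lambda_W)=1$. Smoothly, $\Lambda_W$ is the plat closure of $\sigma_2\sigma_1^{-m}\sigma_2^2$, the two-bridge knot with Conway notation $[1,m,2]=[m+1,2]$. This is the twist knot with $2n+1$ crossings, and since $tb=1$ its chirality is that of $K_{-2n}$.

We will need only the words that begin with $ZZ$, along with the single word $W_0=(ZS)^{n-1}$.

\begin{lemma}\label{lem:dga}
If $W$ begins with $ZZ$, then after changing the signs of some generators, the differential of $\cA_W$ is
\begin{equation}\label{eq:diff}
\begin{gathered}
\partial a_i=\partial p=\partial q=0,\qquad
\partial c_i=\begin{cases}1-a_{i-1}a_i&\text{if the $i$th letter is $Z$,}\\ 1-a_ia_{i-1}&\text{if the $i$th letter is $S$,}\end{cases}\\
\partial e_1=a_m(1+pq)-1,\qquad \partial e_2=t+(1+qp)a_0 .
\end{gathered}
\end{equation}
For $W=W_0$, the same formulas hold mod $2$, except that $\partial p$, $\partial e_1$, and $\partial e_2$ may have additional terms in $I^2$. Here $I$ is the ideal generated by all $c_i$ and all $1-a_{i-1}a_i$.
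\end{lemma}

\begin{proof}
We first list the disks without their signs, by sweeping a vertical line across the diagram as in \cite{Siv}. For $i<j$, let $d_{ij}$ be the sum of the words read counterclockwise along those partial disks that lie to the left of the line and meet it in the segment from strand $i$ to strand $j$. These change as follows, where $i<s$ and $j>s+1$, and entries not mentioned are only renumbered.
\begin{itemize}
\item At $\ell_s$, we have $d'_{s,s+1}=1$, and the other entries involving the new strands are $0$.
\item At a crossing $a=\sigma_s$, we have $\partial a=d_{s,s+1}$ and $d'_{s,s+1}=0$, while
\[
d'_{is}=d_{i,s+1}+d_{is}a,\quad d'_{i,s+1}=d_{is},\quad d'_{sj}=d_{s+1,j},\quad d'_{s+1,j}=d_{sj}+a\,d_{s+1,j}.
\]
\item At a right cusp $c=r_s$, we have $\partial c=1+d_{s,s+1}$ (with $t$ in place of $1$ at the base point), and
\[
d'_{ij}=d_{ij}+(d_{i,s+1}+d_{is}c)(d_{sj}+c\,d_{s+1,j}).
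\]
\end{itemize}
The last rule holds because a resolved right cusp is a crossing followed by a cap, and a disk can either pass over the cap or split in two around it.

Between letters of $W$ there are four strands, and $d_{34}=a_0$ throughout. Put $b=d_{12}$, $u=(d_{13},d_{14})$, and $v=(d_{23},d_{24})$. Just after $a_0$ we have $b=a_0$, $u=(1,0)$, and $v=(0,1)$. Consider a letter with crossing $a$ and right cusp $c$. In either case $\partial a=0$.

If the letter is $Z$, then just after $a$ we have $d_{12}=ba$ and $d_{34}=a$. The entries joining strands $3$ and $4$ to the bottom two strands are $v$ and $0$. No strand lies above $c$, so
\[
\partial c=1+ba,\qquad (b,u,v)\mapsto(a,\,v,\,0).
\]
If the letter is $S$, then just after $a$ we have $d_{12}=a$, $d_{13}=1$, $d_{24}=b$, $d_{34}=ab$, and $d_{14}=d_{23}=0$. The entries joining strands $1,2,3,4$ to the bottom two strands are $0,u,au,v$. Hence
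\[
\partial c=1+ab,\qquad (b,u,v)\mapsto\big(a,\ c(au+cv),\ (1+ba)u+bcv\big).
\]
If $u=(u_1,u_2)$ and $v=(v_1,v_2)$ are the values at the end of $W$, the rest of the front gives
\[
\partial p=v_1,\qquad\partial q=0,\qquad\partial e_1=1+a_m(1+pq)+u_1q,\qquad\partial e_2=t+(1+qp)a_0+qv_2 .
\]

After $ZZ$ there are no partial disks contributing to $u$ or $v$, and this remains so until the end of the word. For $W_0$, work mod $2$: a letter $S$ takes $u,v$ with entries in $I^j$ to $u,v$ with entries in $I^{j+1}$. Since $W_0$ contains at least two letters $S$, the claim for $W_0$ follows.

It remains to fix the signs when $W$ begins with $ZZ$. Changing the signs of the $c_i$ and of $a_1,\dots,a_m$ in turn, we put each $\partial c_i$ in the stated form. Changing the signs of $e_1$, of all the $a_i$ at once, and of $p$ does the same for $\partial e_1$. After a choice of sign for $e_2$, we then have $\partial e_2=t+\eta(1+\delta qp)a_0$ with $\eta,\delta\in\{\pm1\}$. For generic $\alpha,\beta\in\Q$ there is thus a ring map to $\Q$ that kills all odd generators and all boundaries, with $p\mapsto\alpha$, $q\mapsto\beta$, and $t\mapsto-\eta(1+\delta\alpha\beta)/(1+\alpha\beta)$. By Leverson's theorem the image of $t$ is $-1$, so $\eta=\delta=1$.
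\end{proof}

Next we determine the quasi-isomorphism class. For even $k$, let $\cC_k=\Z\langle t^{\pm1},x^{\pm1},p,q,e_1,e_2\rangle$ with $|x|=0$, $|p|=k=-|q|$, $|e_1|=|e_2|=1$, and with only two nonzero differentials,
\[
\partial e_1=x(1+pq)-1,\qquad\partial e_2=t+(1+qp)x .
\]
This dga depends on neither $n$ nor $w$.

\begin{proposition}\label{prop:qi}
If $W$ begins with $ZZ$, then the map $\cA_W\to\cC_k$ that sends $a_i$ to $x^{(-1)^i}$ and $c_i$ to $0$, and fixes $t,p,q,e_1,e_2$, is a quasi-isomorphism.
\end{proposition}

\begin{proof}
Let $B\subset\cA_W$ be the sub-dga generated by the $a_i$ and $c_i$, and let $P=\Z[x^{\pm1}]$. We first show that $B\to P$ is a quasi-isomorphism. In $H_0(B)$ we have $a_0a_1=1=a_1a_2$, so $a_1$ is a unit with inverse $a_0=a_2$. Each later $a_i$ is a one-sided inverse of the unit $a_{i-1}$, and so is its inverse. Thus $H_0(B)=P$.

The standard bimodule resolution of the semi-free dga $B$ computes $P\otimes^{\mathbb L}_BP$ as the complex
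\[
\bigoplus_{i=1}^m P\otimes\hat c_i\otimes P\longrightarrow\bigoplus_{i=0}^m P\otimes\hat a_i\otimes P\longrightarrow P\otimes P .
\]
The image of $\hat c_i$ is a unit multiple of $\hat a_i$ plus a multiple of $\hat a_{i-1}$. Cancelling these pairs leaves the map $\hat a_0\mapsto x\otimes1-1\otimes x$, which is injective with cokernel $P$. So $P\to P\otimes^{\mathbb L}_BP$ is a quasi-isomorphism, and therefore $P\otimes^{\mathbb L}_BJ$ is acyclic, where $J=\ker(B\to P)$. Both $B$ and $J$ lie in nonnegative degrees. If $H_j(J)$ were the lowest nonzero homology group of $J$, we would have
\[
H_j(P\otimes^{\mathbb L}_BJ)=P\otimes_{H_0(B)}H_j(J)=H_j(J)\neq0 .
\]
Hence $J$ is acyclic.

Now filter $\cA_W$ and $\cC_k$ by the number of letters $e_1,e_2$ in a word. The associated graded map is the free product of $B\to P$ with the identity of $F=\Z\langle t^{\pm1},p,q,e_1,e_2\rangle$, where $F$ has zero differential. Split $B=\Z\oplus\overline B$ and $P=\Z\oplus\overline P$ using $x\mapsto1$, and choose a graded splitting $F=\Z\oplus\overline F$. The free product is then the direct sum of the alternating tensor products of $\overline B$ (respectively $\overline P$) and $\overline F$. The map $\overline B\to\overline P$ is a quasi-isomorphism of complexes of free abelian groups, so the associated graded map is a quasi-isomorphism. The filtrations are exhaustive and bounded below, which finishes the proof.
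\end{proof}

\begin{remark}
The map in Proposition~\ref{prop:qi} is surjective, and $\cA_W$ is triangular. So if $W$ and $W'$ begin with $ZZ$ and have the same $k$, we can lift $\cA_W\to\cC_k$ one generator at a time to a quasi-isomorphism $\cA_W\to\cA_{W'}$ fixing $t$. The proof also goes through after setting $t=-1$, and after reducing mod $2$.
\end{remark}

By Lemma~\ref{lem:dga}, an augmentation $\e$ of $\cA_W$ is the same as a pair of elements $\alpha=\e(p)$ and $\beta=\e(q)$ of $R$ such that $1+\alpha\beta$ is a unit. Its other values are $\e(a_i)=x^{(-1)^i}$, where we now write $x=(1+\alpha\beta)^{-1}\in R$. This includes the case $W=W_0$ if $R$ has characteristic $2$, since every augmentation kills $I$.

\begin{proposition}\label{prop:tau}
Suppose that $W$ begins with $ZZ$, or that $W=W_0$ and $R$ has characteristic $2$. Let $\e$ and $\e'$ correspond to $(\alpha,\beta)$ and $(\alpha',\beta')$. Then $K(\e,\e')$ is contractible if and only if $\alpha-\alpha'$ or $\beta-\beta'$ is a unit, and in that case
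\[
\tau(\e,\e')=\pm(x/x')^{w}.
\]
\end{proposition}

\begin{proof}
Since $\e$ and $\e'$ vanish on $I$, the map $D$ vanishes on $I^2$, and we may compute with \eqref{eq:diff} in both cases. We have
\[
-d\hat c_i=\begin{cases}\e(a_{i-1})\,\hat a_i+\e'(a_i)\,\hat a_{i-1}&\text{for a letter $Z$,}\\ \e'(a_{i-1})\,\hat a_i+\e(a_i)\,\hat a_{i-1}&\text{for a letter $S$.}\end{cases}
\]
Replace the basis elements $\hat a_1,\dots,\hat a_m$ by $d\hat c_1,\dots,d\hat c_m$. This change of basis is triangular. Up to sign, its $i$th diagonal entry is $x^{(-1)^{i-1}}$ for a letter $Z$ and $(x')^{(-1)^{i-1}}$ for a letter $S$. There are $n-1$ positions of each parity, so its determinant is $\pm x^{w}(x')^{-w}$.

In the new basis, the $\hat c_i$ and $d\hat c_i$ span a contractible subcomplex with torsion $1$. Let $\overline K$ be the quotient. It remains to see that $\overline K$ is contractible exactly under the stated condition, and that its torsion is $\pm1$.

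For either kind of letter, $\hat a_i=-\hat a_{i-1}/(\e(a_{i-1})\e'(a_{i-1}))$ in $\overline K$. Since $m$ is even, this gives $\hat a_m=\hat a_0$. So $\overline K$ has the form $R^2\to R^3\to R$, with basis $\hat e_1,\hat e_2$; $\hat a_0,\hat p,\hat q$; $\one$. In the basis $\hat a_0,\hat p,\hat q$ we have
\[
d\hat e_1=\left(1/x',\ x\beta',\ x\alpha\right),\qquad d\hat e_2=\left(1/x,\ x'\beta,\ x'\alpha'\right).
\]
Using $\alpha'\beta'-\alpha\beta=1/x'-1/x$, the cross product of these two vectors is
\[
\left(x-x',\ \alpha-\alpha',\ \beta-\beta'\right),
\]
which is exactly the matrix of $d:R^3\to R\one$. If neither $\alpha-\alpha'$ nor $\beta-\beta'$ is a unit, then $x-x'$ is not a unit either, and $\one$ is not a boundary. Otherwise there is a vector $y\in R^3$ with $dy=\one$, and $\det(d\hat e_1,d\hat e_2,y)=1$. Then $\overline K$ is contractible with torsion $\pm1$.
\end{proof}

\begin{proposition}\label{prop:distinct}
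Let each of $W$ and $W'$ be a word that begins with $ZZ$ or has the form $W_0$, possibly of different lengths, with invariants $(k,w)$ and $(k',w')$.
\begin{enumerate}
\item If $\cA_W$ and $\cA_{W'}$ are stable tame isomorphic after setting $t=-1$ and reducing coefficients and gradings mod $2$, then $|w|=|w'|$.
\item If $\cA_W$ and $\cA_{W'}$ are stable tame isomorphic, then $(k',w')=\pm(k,w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), take $R=\F_2(s)$. By Proposition~\ref{prop:tau}, the set of torsions of $\cA_W$ is the set of $w$th powers in $R^\times$. By Proposition~\ref{prop:invariance}, it equals the corresponding set for $\cA_{W'}$. Considering $s^w$ and $s^{w'}$, we see that each of $w,w'$ divides the other.

For (2), we have $|w|=|w'|$ by (1). Suppose that $|k|>|k'|$. Then $W\neq W_0$, since $W_0$ has $k=0$. The augmentation of $\cA_W$ with $\alpha=\beta=0$ is $\Z$-graded, and by \eqref{eq:diff} its linearized homology is nonzero in degree $-|k|$. But $\cA_{W'}$ has no generator in that degree, which contradicts the invariance of linearized homology \cite{Che}. So $|k|=|k'|$, by symmetry. We are done if $k=0$ or $w=0$. Otherwise both words begin with $ZZ$, and we must show that $\sgn(k)w=\sgn(k')w'$. For this we compare the torsion with the image of $t$ in a noncommutative ring.

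Let $N$ be the quotient of $\Q\langle X,Y\rangle$ by all words of length $3$, with $|X|=|k|=-|Y|$ and zero differential. Consider a graded ring map $\rho:\cA_W\to N$ with $\rho\circ\partial=0$. For degree reasons, one of $\rho(p),\rho(q)$ is a multiple of $X$ and the other is a multiple of $Y$, in an order determined by the sign of $k$. Let $\lambda\in\Q$ be the product of the two coefficients. One-sided inverses in $N$ are two-sided, so \eqref{eq:diff} gives
\begin{equation}\label{eq:rho}
\rho(a_0)=\rho(a_m)=1-\rho(pq),\qquad \rho(t)=-1+\rho(pq-qp)=-1+\sgn(k)\,\lambda\,(XY-YX).
\end{equation}
Conversely, these formulas define such a map for any choice of the two coefficients.

Let $\phi:\cA_W\to\cA_{W'}$ preserve torsion. Choose $\rho':\cA_{W'}\to N$ with both coefficients equal to $1$, and let $\lambda$ be the number attached to $\rho=\rho'\phi$. Since $\phi(t)=t$, equation \eqref{eq:rho} gives $\lambda=\sgn(kk')$.

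Now let $R=\Q[X,Y]/(X,Y)^3$, and let $\e:\cA_{W'}\to R$ be the abelianization of $\rho'$. This is an augmentation, with $\e(a_0)=1-XY$ and $\e\phi(a_0)=1-\lambda XY$. Let $\e':\cA_{W'}\to\Q\subset R$ be the augmentation with $\e'(p)=\e'(q)=1$. By Proposition~\ref{prop:tau}, the complex $K(\e,\e')$ is contractible, and the equation $\tau(\e\phi,\e'\phi)=\tau(\e,\e')$ says that
\[
(1-\lambda XY)^{w}=c\,(1-XY)^{w'}
\]
for some $c\in\Q^\times$. Hence $c=1$ and $\lambda w=w'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pair $(z_o,z_e)\in\{0,\dots,n-1\}^2$ is determined by $(k,w)$, and the involution
\[
(z_o,z_e)\mapsto(n-1-z_o,\,n-1-z_e)
\]
corresponds to $(k,w)\mapsto(-k,-w)$. It has $\lceil n^2/2\rceil$ orbits, each containing a pair with $z_o+z_e\geq n-1$. Both entries of such a pair are positive, except in the orbit $\{(n-1,0),(0,n-1)\}$. We represent this orbit by $W_0$, and every other orbit by a word that begins with $ZZ$ and has $z_o+z_e\geq n-1$.

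This gives $\lceil n^2/2\rceil$ Legendrian representatives of $K_{-2n}$ with $tb=1$. By Proposition~\ref{prop:distinct}, their dgas are pairwise not stable tame isomorphic. In particular they are pairwise not Legendrian isotopic, so by \cite[Theorem~1.1]{ENV} they are all of the representatives. This proves (1). For the words other than $W_0$, the integer $k$ takes one of the $n$ values $0,-2,\dots,-2(n-1)$, so (2) follows from Proposition~\ref{prop:qi}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $\cC=\cC_{-2}$. For $1\leq j\leq\lfloor n/2\rfloor$, choose a word beginning with $ZZ$ that has $(z_o,z_e)=(n-j,j)$. Then $k=-2$ and $w=n-2j$, and we apply Propositions~\ref{prop:qi} and~\ref{prop:distinct}(1). As $n$ and $j$ vary, $w$ takes infinitely many values.
\end{proof}

\begin{remark}
The smallest pair in Theorem~\ref{thm:main} with the same $k$ consists of the $m(7_2)$ knots given by $ZZZS$ and $ZZSZ$, for which $(k,w)=(-2,\pm1)$. The smallest pair in Corollary~\ref{cor:main} consists of the nine-crossing knots given by $ZZZZSS$ and $ZZZSZS$, for which $w=0$ and $w=2$.
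\end{remark}

\section{Doubly Lagrangian slice knots}\label{sec:slice}

In this section augmentations preserve the $\Z$-grading. We have $\cA(U)=\Z\langle t^{\pm1},a\rangle$ with $\partial a=1+t$, and we write $\e_U:\cA(U)\to\Z$ for its augmentation. A concordance $L$ from $U$ to $\Lambda$ induces a dga map $\Phi_L:\cA(\Lambda)\to\cA(U)$, by \cite{EHK} and its lift to $\Z[t^{\pm1}]$ described in \cite[Section~3]{NRSS}. It therefore induces an augmentation $\e_L=\e_U\circ\Phi_L$ with $\e_L(t)=-1$.

Given a dga map $\rho$, an \emph{$(\id,\rho)$-derivation} is a map $H$ of degree $1$ with
\[
H(fg)=H(f)\rho(g)+(-1)^{|f|}fH(g).
\]
Its values on $t$ and on the free generators can be prescribed arbitrarily, and the identity $\partial H+H\partial=\id-\rho$ can be checked on these generators. For example, the $(\id,\e_U)$-derivation with $H(t)=a$ and $H(a)=0$ shows that $\e_U$ is a quasi-isomorphism.

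The geometric input is the following combination of known results. For a dga $A$ over a field, write $D(A)$ for the derived category of all dg modules.

\begin{theorem}[\cite{AE,EL,GPS1,GPS2,Li}]\label{thm:input}
Let $\Lambda_-\prec\Lambda_+$ be Legendrian knots with rotation number $0$, and let $\F$ be a field. Then there is a fully faithful exact functor $D(\cA(\Lambda_-)\otimes\F)\to D(\cA(\Lambda_+)\otimes\F)$.
\end{theorem}

In detail, view $\Lambda$ as a stop in the boundary of $\mathbb{C}^2$. The partially wrapped Fukaya category of $(\mathbb{C}^2,\Lambda)$ is generated by the linking disk of $\Lambda$ \cite{GPS1}. The endomorphism algebra of this disk is quasi-isomorphic to $\cA(\Lambda)\otimes\F$; this is \cite[Conjecture~3]{EL}, proved in \cite[Theorems~1.1 and~1.2]{AE}. By \cite{GPS2}, it follows that $D(\cA(\Lambda)\otimes\F)$ is the category of all microsheaves on the relative skeleton of $(\mathbb{C}^2,\Lambda)$. Finally, Li \cite[Theorem~1.1 and Section~3]{Li}, building on Nadler and Shende \cite{NS}, associates to a concordance a fully faithful functor between these microsheaf categories. We need this functor on all microsheaves, where it is constructed, and not only its restriction to proper objects. The Floer-theoretic counterpart is Sylvan's theorem that Viterbo transfer to a Weinstein subdomain is a homological epimorphism \cite{Syl}. We will not need to compare the functor with any dga map.

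\begin{proposition}\label{prop:homology}
If $\Lambda\prec U$, then any augmentation $\e:\cA(\Lambda)\to\Z$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
The rotation number of $\Lambda$ is $0$, since it is a concordance invariant. Let $\F$ be a prime field and put $A=\cA(\Lambda)\otimes\F$. Since $\e_U$ is a quasi-isomorphism, Theorem~\ref{thm:input} gives a fully faithful exact functor $G:D(A)\to D(\F)$. The augmentation shows that $A$ is not acyclic, so $G(A)$ is a nonzero graded vector space. Idempotents split in $D(A)$, so some shift $E$ of a summand of $A$ satisfies $G(E)\cong\F$.

A homogeneous basis of $G(A)\cong\Hom^*(E,A)$ defines a map $g$ from a direct sum of shifts of $E$ to $A$. The map $G(g)$ is surjective and hence split, so $g$ is split as well. Since $A$ is a compact object, it is a summand of a finite sum of shifts of $E$. Thus $G(A)$ is finite dimensional, and $H_*(A)$, being its graded endomorphism ring up to taking opposites, is a matrix algebra over $\F$. As $\e$ gives a unital ring map $H_*(A)\to\F$, the matrices have size $1$.

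Therefore the complex $\ker\e$ of free abelian groups becomes acyclic over every prime field. Its homology is a torsion group on which every prime acts invertibly, and so is zero.
\end{proof}

The remaining step is algebraic.

\begin{proposition}\label{prop:trade}
Let $\cA=\Z\langle t^{\pm1},a_1,\dots,a_r\rangle$ be a triangular dga, and let $\e:\cA\to\Z$ be an augmentation with $\e(t)=-1$ that is a quasi-isomorphism. Then $\cA$ is stable tame isomorphic to $\cA(U)$.
\end{proposition}

\begin{proof}
Write $a_0=t$. We will build dgas $\cA\subset\cC\subset\cY$, and show that up to tame isomorphism $\cC$ is an iterated stabilization of $\cA(U)$, while $\cY$ is an iterated stabilization both of $\cA$ and of $\cC$.

First, there is an $(\id,\e)$-derivation $H:\cA\to\ker\e$ with $\partial H+H\partial=\id-\e$. Indeed, if $H$ has been defined on $a_0,\dots,a_{i-1}$, then $a_i-\e(a_i)-H(\partial a_i)$ is a cycle in the acyclic complex $\ker\e$, and we let $H(a_i)$ be a primitive of it in $\ker\e$.

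Let $\cC=\cA\langle b_0,\dots,b_r\rangle$ with $|b_i|=|a_i|+1$. Let $\sigma:\cA\to\cC$ be the $(\id,\e)$-derivation with $\sigma(a_i)=b_i$, and set
\[
\partial b_i=a_i-\e(a_i)-\sigma(\partial a_i).
\]
By induction on $i$ we have $\partial\sigma+\sigma\partial=\id-\e$ and $\partial^2=0$. Note that $\partial b_0=1+t$, and that for $i\geq1$ the element $\partial b_i-a_i$ involves only generators with index less than $i$. Replacing $a_i$ by $\partial b_i$ for $i\geq1$ is thus a tame change of generators. It exhibits $\cC$ as an iterated stabilization of $\Z\langle t^{\pm1},b_0\rangle=\cA(U)$.

Define $\rho:\cC\to\cA$ to be the identity on $\cA$, with $\rho(b_i)=H(a_i)$. Since $\rho\sigma=H$, this is a dga map. Let $\cY=\cC\langle c_0,\dots,c_r\rangle$ with $|c_i|=|b_i|+1$. Let $\theta:\cC\to\cY$ be the $(\id,\rho)$-derivation that vanishes on $\cA$ and sends $b_i$ to $c_i$, and set
\[
\partial c_i=b_i-\rho(b_i)-\theta(\partial b_i).
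\]
Again $\partial\theta+\theta\partial=\id-\rho$ and $\partial^2=0$, by induction on $i$. The element $\sigma(\partial a_i)$ is a left $\cA$-linear combination of $b_0,\dots,b_{i-1}$, so
\begin{equation}\label{eq:linear}
\partial c_i=b_i-H(a_i)+\sum_{j<i}f_{ij}c_j\qquad\text{with }f_{ij}\in\cA .
\end{equation}
Replacing $b_i$ by $\partial c_i$ for all $i$ is a tame change of generators, which exhibits $\cY$ as an iterated stabilization of $\cA$. In particular $H_*(\cY)=\Z$.

It remains to compare $\cY$ with $\cC$. Let $J$ be the kernel of the augmentation $\e\rho:\cC\to\Z$. It is acyclic because $H_*(\cC)=\Z$, and it contains each $b_i-H(a_i)$. We claim that there are homogeneous elements
\[
c_i'\in c_i+J+\sum_{j<i}Jc_j\qquad\text{with}\qquad\partial c_i'\in N_i:=\bigoplus_{j<i}\Z c_j' .
\]
Suppose that they have been found for all indices less than $i$. Then there is a decomposition of complexes
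\[
\cC\oplus\bigoplus_{j<i}\cC c_j=\cC\otimes(\Z\oplus N_i)=\Z\oplus N_i\oplus\big(J\otimes(\Z\oplus N_i)\big),
\]
whose last summand is acyclic. By \eqref{eq:linear}, the cycle $\partial c_i$ lies in this complex, and its component in $\Z$ is zero. Its component in the last summand is $\partial u$ for some $u$ in that summand, and we take $c_i'=c_i-u$. This proves the claim.

Passing from the $c_i$ to the $c_i'$ is tame, and it presents $\cY$ as the free product of $\cC$ with the tensor algebra of the complex $N=\bigoplus_i\Z c_i'$. Then $\Z\oplus N$ is a direct summand of the complex $\cY$, so $N$ is acyclic. An acyclic complex of free abelian groups of finite total rank is a direct sum of complexes $\Z\xrightarrow{1}\Z$. The change of basis that displays this is tame, because $GL_d(\Z)$ is generated by elementary matrices and sign changes. Hence $\cY$ is an iterated stabilization of $\cC$, up to tame isomorphism.
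\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slice}]
Since $\Lambda\prec U$, Proposition~\ref{prop:homology} shows that $\e_L=\e_U\circ\Phi_L$ is a quasi-isomorphism. So is $\e_U$, and therefore so is $\Phi_L$. Applying Proposition~\ref{prop:trade} to $\e_L$ gives the stable tame isomorphism.
\end{proof}

\begin{remark}
The stable tame isomorphism realizes $\Phi_L$ up to dga homotopy. Indeed, it provides homotopy inverse maps $\phi:\cA(\Lambda)\to\cA(U)$ and $\psi:\cA(U)\to\cA(\Lambda)$. The composition $\Phi_L\psi$ fixes $t$ and changes $a$ by a cycle of degree $1$, which is a boundary. So $\Phi_L\psi$ is homotopic to the identity, and $\Phi_L$ is homotopic to $\phi$. Stable tame isomorphisms and homotopies descend when we make $t$ central, set $t=-1$, or reduce mod $2$, so Theorem~\ref{thm:slice} holds for those versions of the dga as well.
\end{remark}

\end{document}
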